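# Smooth stability of Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract** We determine the finitely generated, torsion-free, non-elementary Kleinian groups in $\mathrm{PSL}_2(\mathbb C)$ for which every nearby smooth action on the sphere is smoothly conjugate to an action by Möbius transformations. They are the groups whose compact core has incompressible boundary and convex cocompact window. We also solve this problem for convex cocompact groups in every dimension and find all small smooth deformations of the one-ended ones. The proofs use a vanishing theorem for cocycles and the spectral decomposition of a conformally invariant operator.

## 1 Introduction

Let $G$ be the group of Möbius transformations of $S^n$, $n\ge2$. Let $\Gamma\subset G$ be a *Kleinian group*, by which we mean a finitely generated, discrete, non-elementary subgroup, and write $\iota$ for the inclusion. We call $\Gamma$ *smoothly stable* if every homomorphism $\rho:\Gamma\to\mathrm{Diff}^\infty(S^n)$ that is sufficiently $C^\infty$-close to $\iota$ on generators is smoothly conjugate to a homomorphism into $G$.

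Sullivan [28] showed that the topological dynamics of a convex cocompact group on its limit set survive $C^1$-small perturbations. Ghys [15] proved the analogue of smooth stability for cocompact Fuchsian groups acting on the circle. In higher dimensions one has the following result [17, 32].

**Theorem 1** (Kanai, Yue) *Cocompact lattices in $G$ are smoothly stable.*

There are versions of Theorem 1 for lattices of higher rank [19, 9], and Sullivan's theorem has been widely generalised [18]. How large a group must be to have locally rigid actions is a question raised in Fisher's survey [12]. We have found no proof of smooth stability in the literature for a Kleinian group other than a cocompact lattice. In particular, the question seems to have remained open for cusped hyperbolic 3-manifolds of finite volume and for quasi-Fuchsian groups.

We answer it for all torsion-free $\Gamma\subset\mathrm{PSL}_2(\mathbb C)$. By tameness [1, 10], $\Gamma\backslash\mathbb H^3$ contains a compact core $M$ with complement $\partial M\times(0,\infty)$. Let $\tilde M\subset\mathbb H^3$ be its preimage. A *window subgroup* is the intersection of the stabilisers of two distinct components of $\partial\tilde M$. When $\partial M$ is incompressible, these subgroups carry the essential immersed annuli of $M$. We count trivial groups and loxodromic cyclic groups as convex cocompact.

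**Theorem 2** *A torsion-free Kleinian group $\Gamma\subset\mathrm{PSL}_2(\mathbb C)$ is smoothly stable if and only if $\partial M$ is incompressible (possibly empty) and every window subgroup is convex cocompact.*

**Corollary 1** *Let $\Gamma$ be as in Theorem 2.*

(i) *If $\Gamma$ has finite covolume, it is smoothly stable. Thus its small smooth deformations all come from the representation variety, as in Thurston's hyperbolic Dehn surgery.*

(ii) *If $M$ is acylindrical, then $\Gamma$ is smoothly stable, even if it is geometrically infinite.*

(iii) *If $\Gamma$ is isomorphic to the fundamental group of a closed orientable surface, it is smoothly stable if and only if it is quasi-Fuchsian.*

Indeed, the window subgroups are trivial in (i) and (ii), and equal to $\Gamma$ in (iii). In higher dimensions a further kind of deformation appears, the twisted Möbius actions of Definition 2.

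**Theorem 3** *Let $\Gamma\subset G$ be a convex cocompact Kleinian group, with $n\geq 2$ arbitrary.*

(i) *If $\Gamma$ has one end, every smooth action close to $\iota$ is smoothly conjugate to a twisted Möbius action.*

(ii) *Otherwise $\iota$ is a limit of smooth actions that are not $C^1$-conjugate to real analytic actions.*

(iii) *$\Gamma$ is smoothly stable if and only if it has one end and finite centraliser in $G$.*

In Sect. 2 an invariant operator turns cocycles of vector fields into cocycles of weight $n+1$, a weight in which Poincaré series converge. A partition of unity then shows that these are coboundaries, provided that no point of the sphere separates $\Gamma$ at infinity. Section 3 deduces the nonlinear statement, Theorem 4. Section 4 verifies the separation condition. Section 5 constructs the exotic deformations and completes the proofs.

Trivialising a cocycle by a partition of unity together with the spectral theory of an invariant operator is a technique used by Neururer [25] for Eichler cohomology of real weight. Our operator is a Knapp–Stein operator [20], whose spectrum is known [8]. Definition 1 is related to the connectivity conditions of Bieri and Geoghegan [5]. The twisting construction is due to Uchida [31], and Sect. 5 uses a form of bending [16, 13].

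### 1.1 Preliminaries

We use the ball model of $\mathbb H^{n+1}$, with origin $o$. The conformal factor of $g\in G$ at $x\in S^n$ is

$$|g'(x)|=\frac{1-|g^{-1}o|^2}{|x-g^{-1}o|^2},\tag{1}$$

and we put $\ell_g=\log|g'|$. Since $\Gamma$ is discrete,

$$\sum_{g\in\Gamma}(1-|go|)^{n+1}<\infty.\tag{2}$$

Fix a loxodromic $p\in\Gamma$ and a finite symmetric generating set $S$ containing $p,p^2,\dots,p^{d+1}$, where $d=\dim G$. A *word* is an element of the free monoid on $S$; we use the same letter for its value in $\Gamma$. A *path* is a finite sequence $g_0,g_1,\dots$ in $\Gamma$ with $g_q^{-1}g_{q+1}\in S$. Subsets $E_j$ of the closed ball *accumulate only on* $E$ if every subsequential limit of points $x_j\in E_j$ lies in $E$.

**Definition 1** $\Gamma$ is *unseparated* if the following holds for each $\xi\in S^n$. Whenever $g_jo$ and $h_jo$ converge to points of $S^n\setminus\{\xi\}$, there are paths $\pi_j$ from $g_j$ to $h_j$ such that the sets $\pi_jo$ accumulate only on $S^n\setminus\{\xi\}$.

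This condition depends neither on $S$ nor on the base point.

Identify $G$ with $\mathrm O^+(n+1,1)$, and $S^n$ with the section $x_0=1$ of the positive light cone $\mathcal C$. Let $\mathfrak g$ be the Lie algebra of $G$. For small $Z\in\mathfrak g$, each orbit of the flow $y\mapsto e^\tau e^{\tau Z}y$ on $\mathcal C$ crosses $S^n$ once, transversally. Let $\pi_Z:\mathcal C\to S^n$ be the resulting analytic projection, and set

$$g^Z=\pi_Z\circ g|_{S^n}.$$

Then $g^0$ is the usual action of $g$, and for $Z=0$ the flow time from $gx$ to $S^n$ is $\ell_g(x)$. If $g_1$ commutes with $Z$, then $g_1^Zg_2^Z=(g_1g_2)^Z$.

**Definition 2** If $\sigma:\Gamma\to G$ is a homomorphism whose image commutes with $Z$, we call $\sigma^Z:\gamma\mapsto\sigma(\gamma)^Z$ a *twisted Möbius action*.

**Lemma 1** *Suppose $Z$ commutes with two loxodromic elements without a common fixed point, and let $g$ be one of them. Then $S^n$ is covered by two analytic charts onto $\mathbb R^n$ in which $g^Z$, respectively its inverse, is a contracting linear similarity. If $Z\ne0$, then $g^Z$ preserves no continuous conformal structure.*

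*Proof* The group $e^{\tau Z}$ preserves four null lines and the Lorentz form, so it fixes these lines pointwise. Hence there are coordinates in which $\mathcal C$ has equation $x_+x_-=|x|^2$, the element $Z\in\mathfrak{so}(n)$ acts only on $x$, and
$$g(x_+,x,x_-)=(e^lx_+,mx,e^{-l}x_-),\qquad l>0,\ m\in\mathrm O(n).$$
The sections $x_+=1$ and $x_-=1$ give the charts. Their transition map is
$$\Psi(x)=|x|^{-2}e^{-2\log|x|\,Z}x.$$

Arbitrarily high powers of a linear similarity have rotation part arbitrarily close to the identity. An invariant continuous conformal structure is therefore constant in both charts. Represent it there by positive definite matrices $q,q'$ of determinant 1.

For $|x|=1$ we have $D_x\Psi(u)=u-2(x\cdot u)(1+Z)x$. This map is the identity on $x^\perp$ and negates $(1+Z)x$. It has determinant $-1$, so it is an isometry from $q$ to $q'$. Varying $x$ gives $q=q'$, and then $(1+Z)x$ is $q$-orthogonal to $x^\perp$ for every $x$. Thus $q(1+Z)$ is scalar, so $Z$ is symmetric and $Z=0$. □

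**Lemma 2** *Let $B$ be a contracting linear similarity of $\mathbb R^n$ and $F$ a smooth diffeomorphism of $S^n$. A germ $h$ at $0$ of a $C^1$-diffeomorphism with $hB=Fh$ is smooth. It is analytic if $F$ is.*

*Proof* The eigenvalues of $DF$ at $h(0)$ have the same modulus, less than 1, so there are no resonances. By the theorems of Sternberg and Poincaré [27], $F$ is smoothly, respectively analytically, linearisable there. We may thus assume $F=B$ and $Dh(0)=1$. Then $h(x)=\lim B^{-N}h(B^Nx)=x$. □

### 1.2 Cohomology

For a vector field $u$ on $S^n$ and $g\in G$, define the action of weight $r$ by

$$u|_rg=|g'|^{r+1}(Dg)^{-1}(u\circ g).$$

The length of $u|_rg$ at $x$ is $|g'(x)|^r|u(gx)|$. Weight $-1$ is the usual pullback, written $u|g$. We regard $\mathfrak g$ as a space of vector fields, so that $X|g=\mathrm{Ad}(g^{-1})X$.

A *cocycle* of weight $r$ is a map $c$ from $\Gamma$ to vector fields with $c(gh)=c(g)|_rh+c(h)$. It is a *coboundary* if $c(g)=f|_rg-f$ for some $f$.

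Let $H^m$ be the $L^2$-Sobolev space of maps $S^n\to\mathbb R^{n+1}$, with norm $\|\cdot\|_m$. Let $\mathcal X^m$ be the subspace of tangent fields and $P$ the pointwise projection onto it. We use the standard orthogonal decomposition

$$\mathcal X^0=\bigoplus_{l\ge1}(V_l'\oplus V_l'').$$

Here $V_l'$ consists of the divergence-free fields whose components are spherical harmonics of degree $l$, and $V_l''$ of the gradients of spherical harmonics of degree $l$. The Hodge Laplacian is scalar on each summand, with eigenvalue comparable to $l^2$. Moreover $\mathfrak g=V_1'\oplus V_1''$.

## 2 Cocycles of weight $n+1$

**Proposition 1** *There are a bounded operator $A:\mathcal X^{n+2}\to\mathcal X^0$ and an automorphism $L$ of the vector space $\mathfrak g$ with the following properties. The kernel of $A$ is $\mathfrak g$, its image is $\mathfrak g^\perp$, and it maps $\mathcal X^{m+n+2}$ to $\mathcal X^m$. For $g\in G$ and $X\in\mathfrak g$,*

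$$A(u|g)=(Au)|_{n+1}g,\qquad A(\ell_g\,X|g)+L(X|g)=(LX)|_{n+1}g.\tag{3}$$

*Proof* Write $\boldsymbol\Gamma$ for Euler's Gamma function. For $\operatorname{Re}r<n+1$, let $A_r$ act on $V_l'$ and $V_l''$ by

$$(n-r-1)\frac{\boldsymbol\Gamma(l+n-r)}{\boldsymbol\Gamma(l+r)}\qquad\text{and}\qquad(r-1)\frac{\boldsymbol\Gamma(l+n-r)}{\boldsymbol\Gamma(l+r)}$$

respectively. We claim that for smooth $u$

$$A_r(u|_rg)=(A_ru)|_{n-r}g.\tag{4}$$

Both sides are holomorphic in $r$, so we may assume that $a=n-r$ lies in $(-1,0)$. Put $\delta=|x-y|^2$ and define an operator $I_a$ by

$$\langle u_1,I_au_2\rangle=-\frac12\iint\delta^{1-a}\,\partial_{u_1(x)}\partial_{u_2(y)}\log\delta\;dx\,dy.$$

Since $\delta(gx,gy)=|g'(x)||g'(y)|\delta(x,y)$, this form is invariant in weight $r$. The $L^2$ pairing between weights $r$ and $n-r$ is also invariant, so $I_a$ satisfies (4).

Let $K_a$ be the operator with kernel $\delta^{-a}$, acting componentwise. Differentiating $\delta=2-2x\cdot y$ and integrating by parts gives

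$$I_a=\frac{a-1}aPK_a-\frac1{2a(a-1)}\nabla K_{a-1}\operatorname{div}.$$

By the Funk–Hecke formula, $K_a$ acts on harmonics of degree $l$ by

$$m_l(a)=2^{n-2a}\pi^{n/2}\frac{\boldsymbol\Gamma(n/2-a)\,\boldsymbol\Gamma(l+a)}{\boldsymbol\Gamma(a)\,\boldsymbol\Gamma(l+n-a)}.$$

So $I_a$ acts on $V_l'$ by $\frac{a-1}am_l(a)$.

If $Y$ is a homogeneous harmonic polynomial of degree $l$, with Euclidean gradient $U$, then its spherical gradient is

$$\frac{l+n-1}{2l+n-1}U-l\Big(xY-\frac U{2l+n-1}\Big).$$

The two terms have components of degrees $l-1$ and $l+1$. Hence $I_a$ acts on $V_l''$ by

$$\frac{a-1}a\cdot\frac{(l+n-1)m_{l-1}(a)+l\,m_{l+1}(a)}{2l+n-1}+\frac{l(l+n-1)}{2a(a-1)}m_l(a-1)=\frac{n-1-a}am_l(a).$$

Thus $I_a$ is a non-zero multiple of $A_r$, which proves (4).

Take $A=A_{-1}$. Its multipliers have size comparable to $l^{n+2}$ for $l\ge2$. For $l=1$ the multipliers of $A_r$ have a simple zero at $r=-1$. Let $L$ be the derivative at $r=-1$ of the restriction of $A_r$ to $\mathfrak g$. The two identities in (3) are (4) and its derivative. □

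Let $\eta_\pm=\lim_{N\to\infty}p^{\mp N}o$. Fix a smooth partition of unity $\chi_++\chi_-=1$ on $S^n$ with $\chi_\pm=0$ near $\eta_\pm$.

**Lemma 3** *Let $\Gamma$ be unseparated and $0<\theta<1$. For large $N$ the words $p_\pm=p^{\pm N}$ satisfy $|p_\pm'|<\theta$ on $\operatorname{supp}\chi_\pm$. Moreover, for each $s\in S$ there are finitely many smooth functions $\psi_\alpha\ge0$, signs $i_\alpha,j_\alpha$, and finite sequences of words*

$$w_{\alpha,0}=p_{i_\alpha},\qquad w_{\alpha,q+1}=s_{\alpha,q}w_{\alpha,q}\quad(s_{\alpha,q}\in S),$$

*such that:*

(i) *the last word of each sequence equals $p_{j_\alpha}s$ in $\Gamma$;*

(ii) *the $\psi_\alpha$ with $(i_\alpha,j_\alpha)=(i,j)$ add up to $\chi_i\cdot(\chi_j\circ s)$;*

(iii) $\displaystyle\sum_{\alpha,q}\ \sup_{\operatorname{supp}\psi_\alpha}|w_{\alpha,q}'|^{n+1}<\theta.$

*Proof* The first assertion follows from (1). Let $\xi$ lie in the support of $\chi_i\cdot(\chi_j\circ s)$. As $N\to\infty$, the points $p_i^{-1}o$ and $(p_js)^{-1}o$ tend to $\eta_i$ and $s^{-1}\eta_j$, which both differ from $\xi$.

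Join $p_i^{-1}$ to $(p_js)^{-1}$ by paths $\pi_N$ as in Definition 1, without repeated vertices. They leave every finite subset of $\Gamma$, and $\pi_No$ eventually stays away from $\xi$. By (1) and (2), $\xi$ has a neighbourhood $U_\xi$ with

$$\sum_{g\in\pi_N}\sup_{U_\xi}|(g^{-1})'|^{n+1}\to0.$$

Cover the support by finitely many $U_\xi$, independently of $N$, and split $\chi_i\cdot(\chi_j\circ s)$ accordingly. For large $N$ the inverses of the vertices of the paths give the words. □

**Proposition 2** *If $\Gamma$ is unseparated, every cocycle of weight $n+1$ with values in continuous vector fields is the coboundary of a continuous field.*

*Proof* Apply Lemma 3 with $\theta=1/2$. The operator $f\mapsto\sum_i\chi_i\,f|_{n+1}p_i$ is a strict contraction in the supremum norm. So we can solve
$$\sum_i\chi_i(f|_{n+1}p_i-f)=\sum_i\chi_ic(p_i).$$
After subtracting the coboundary of $f$, we have $\sum_i\chi_ic(p_i)=0$. The cocycle relation then gives $\sum_j(\chi_j\circ s)c(p_js)=c(s)$. Therefore

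$$c(s)=\sum_\alpha\psi_\alpha\big(c(p_{j_\alpha}s)-c(p_{i_\alpha})\big)=\sum_{\alpha,q}\psi_\alpha\,c(s_{\alpha,q})|_{n+1}w_{\alpha,q}.$$

By (iii), $\max_s\|c(s)\|_\infty\le\frac12\max_s\|c(s)\|_\infty$, so $c=0$. □

**Lemma 4** *A continuous field $f$ with $f|_{n+1}s-f\in\mathfrak g$ for all $s\in S$ is zero.*

*Proof* The $d+2$ fields $f|_{n+1}p^i$, $0\le i\le d+1$, lie in $\mathbb Rf+\mathfrak g$ and so are linearly dependent. If $f\neq0$, it follows that $|_{n+1}p$ has a continuous complex eigenfield $f_1\ne0$, with eigenvalue $z\ne0$. If $x$ is not fixed by $p$, then
$$|z|^N|f_1(x)|=|(p^N)'(x)|^{n+1}|f_1(p^Nx)|\to0$$
both as $N\to+\infty$ and as $N\to-\infty$. So $f_1=0$, a contradiction. □

## 3 The deformation theorem

**Theorem 4** *Let $\Gamma$ be unseparated. Every smooth action $\rho$ sufficiently close to $\iota$ has the form $h\sigma^Zh^{-1}$, with $\sigma^Z$ a twisted Möbius action and $h$ a smooth diffeomorphism. If $\rho$ is analytic, so is $h$. As $\rho\to\iota$ one can take $\sigma\to\iota$, $Z\to0$, and $h\to\mathrm{id}$ in $C^1$.*

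The proof occupies this section. Put $k=2n+3$. For $m>n/2$, the space $H^m$ is an algebra, and composition on the left with a smooth map is a smooth operation on it. Composition on the right with a smooth diffeomorphism is bounded and jointly continuous.

For $g\in G$ put $\Theta_g=(Dg)^{-1}(P\circ g)$. Let $0\le\psi\le1$ be smooth and let $F$ be $C^\infty$-close to $g$. Isolating the term with $m$ derivatives on $u$ and changing variables gives

$$\|\psi\,\Theta_g(u\circ F)\|_m\le C_m\sup_{\operatorname{supp}\psi}|g'|^{m-1-n/2}\,\|u\|_m+C'\|u\|_{m-1}.\tag{5}$$

Here $C_m$ depends only on $m$ and $n$, while $C'$ may also depend on $\psi$ and $g$.

Let $\lambda=((X_s)_{s\in S},Z)\in\mathfrak g^S\times\mathfrak g$ be small, and set $g_s=s\exp X_s$. For a word $w=s_1\cdots s_m$ write

$$g_w=g_{s_1}\cdots g_{s_m},\qquad\sigma_\lambda(w)=g_{s_1}^Z\circ\dots\circ g_{s_m}^Z.$$

No relations are imposed on $\lambda$. For small $\phi\in\mathcal X^{k+1}$ let $h(x)=(x+\phi(x))/|x+\phi(x)|$, and define

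$$h^w=\rho(w)^{-1}\circ h\circ\sigma_\lambda(w),\qquad v(w)=h^w-h,\qquad Y_s=Z|g_s-Z.$$

Our aim is to make all $v(s)$ and $Y_s$ vanish.

### 3.1 Choice of the parameters

A tuple $u=(u_s)_{s\in S}$ of vector fields extends to words by $u(\emptyset)=0$ and $u(sw)=u_s|w+u(w)$. Put

$$\mathcal D(\phi,\lambda)_s=\phi|s-\phi+X_s+\ell_s\,Z|s.$$

For $\rho=\iota$, Taylor's formula gives

$$v(w)=\mathcal D(\phi,\lambda)(w)+O\big((\|\phi\|_{k+1}+|\lambda|)^2\big)\quad\text{in }H^k.\tag{6}$$

Fix the data of Lemma 3 for a sufficiently small $\theta$, depending only on $n$. Set

$$b=\sum_i\chi_iv(p_i),\qquad\beta(u)=\sum_i\chi_iu(p_i),\qquad T\phi=\sum_i\chi_i\,\phi|p_i,$$

so that $\beta\mathcal D(\phi,0)=T\phi-\phi$.

Let $Q$ be the projection onto $\bigoplus_{l\le l_0}(V_l'\oplus V_l'')$. It is bounded on $\mathcal X^m$ uniformly in $l_0$, and $\|u\|_{m-1}\le Cl_0^{-1}\|u\|_m$ on its kernel. By (5) we can fix $l_0$ so large that

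$$u\mapsto(1-Q)P\sum_i\chi_i\Theta_{p_i}\big(u\circ\sigma_\lambda(p_i)\big)\tag{7}$$

has norm at most $1/4$ on $\ker Q\cap\mathcal X^m$, for $m\in\{n+2,k+1\}$ and all small $\lambda$. At $\lambda=0$ this operator is $(1-Q)T$.

Consequently, for every $\mu=(\phi_0,\lambda)$ with $\phi_0\in\operatorname{im}Q$, there is exactly one $\phi^{\rm lin}(\mu)\in\mathcal X^{n+2}$ that solves
$$Q\phi=\phi_0,\qquad(1-Q)\beta\mathcal D(\phi,\lambda)=0.$$
So the space

$$\mathcal E=\{u=\mathcal D(\phi,\lambda):\ \phi\in\mathcal X^{n+2},\ \lambda\in\mathfrak g^S\times\mathfrak g,\ (1-Q)\beta(u)=0\}$$

is finite-dimensional. Let $\Pi$ be the $L^2$-orthogonal projection onto $\mathcal E$.

**Lemma 5** *For $\rho$ close to $\iota$ there are $\phi\in\mathcal X^{k+1}$ and $\lambda$, tending to zero as $\rho\to\iota$, such that*

$$(1-Q)Pb=0,\qquad\Pi\big((v(s))_{s\in S}\big)=0.\tag{8}$$

*Proof* Write $\phi=\phi_0+\phi_1$ with $\phi_1\in\ker Q$. The first equation says that $\phi_1$ is a fixed point of $\phi_1\mapsto\phi_1+(1-Q)Pb$. The derivative of this map differs from (7) by an operator whose norm on $\mathcal X^{k+1}$ tends to zero as $(\rho,\phi,\lambda)\to(\iota,0,0)$.

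The contraction principle gives a solution $\phi(\rho,\mu)$, continuous in both arguments, with $\|\phi(\iota,\mu)\|_{k+1}=O(|\mu|)$. By (6) and the bound on $(1-Q)T$, we have $\phi(\iota,\mu)=\phi^{\rm lin}(\mu)+O(|\mu|^2)$ in $\mathcal X^{n+2}$. Hence for $\rho=\iota$

$$\Pi v=\mathcal D(\phi^{\rm lin}(\mu),\lambda)+O(|\mu|^2).$$

The linear term maps onto $\mathcal E$. Restrict $\mu$ to a complement of its kernel. Then $\mu\mapsto\Pi v$ has Brouwer degree $\pm1$ on every sufficiently small ball about $0$. The same holds on such a ball for $\rho$ close enough to $\iota$, which gives a zero. □

### 3.2 Vanishing of the error

**Proposition 3** *If $\rho$ is sufficiently close to $\iota$ and $\phi,\lambda$ are as in Lemma 5, then $v(s)=0$ and $Y_s=0$ for all $s\in S$.*

*Proof* Put $|Y|=\max_s|Y_s|$ and

$$t=\max_s\|v(s)\|_k+|Y|,\qquad t'=\max_s\|v(s)\|_{k-1}+|Y|.$$

Suppose that $t>0$ along a sequence $\rho\to\iota$. All limits below are taken along this sequence, and implied constants may depend on the words involved.

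*Step 1: products of words.* We have $h^{w_1w}=\rho(w)^{-1}\circ h^{w_1}\circ\sigma_\lambda(w)$. Extend $\rho(w)^{-1}$ to be constant on rays from the origin. The mean value formula gives

$$v(w_1w)-v(w)=(\Theta_w+o(1))\,\big(v(w_1)\circ\sigma_\lambda(w)\big),\tag{9}$$

where $o(1)$ is a matrix function tending to zero in $H^k$. In particular $\|v(w)\|_k=O(t)$ and $\|v(w)\|_{k-1}=O(t')$.

Since $(h^w+h)\cdot v(w)=0$, the normal component of $v(w)$ is $o(t)$ in $H^k$. As $Q$ has finite rank, (8) implies

$$\|b\|_k=O(t')+o(t).\tag{10}$$

*Step 2: relations.* Let $\tau$ be the flow time from $g_wx$ to $S^n$, so that $\tau\to\ell_w$. Invariance of $\pi_Z$ under the flow gives

$$g_s^Zg_w^Z(x)=\pi_Z\big(g_s\,e^{-\tau(Z+Y_s)}e^{\tau Z}g_wx\big).$$

Expanding in $Y_s$ and using induction on the length of $w$, we obtain

$$\sigma_\lambda(w)=g_w^Z+Dw\cdot E_Y(w)+o(|Y|)\quad\text{in }C^\infty,\tag{11}$$

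where $E_Y(\emptyset)=0$ and $E_Y(sw)=E_Y(w)-\ell_w\,Y_s|w$.

Let $w,w'$ have the same value $\gamma\in\Gamma$, and put $K=\rho(\gamma)^{-1}\circ h$. Then
$$v(w)-v(w')=K\circ\sigma_\lambda(w)-K\circ\sigma_\lambda(w').$$
The maps $K$ tend to $\gamma^{-1}$ in $H^{k+1}$, so they are uniformly bi-Lipschitz. By Step 1 and (11), $g_w^Z-g_{w'}^Z=O(t')$ in $C^0$.

The map $g\mapsto g^Z$ is an immersion near $\gamma$, uniformly for small $Z$. Hence $X=\log(g_{w'}^{-1}g_w)$ is $O(t')$. Now (11) shows that $\sigma_\lambda(w)-\sigma_\lambda(w')=O(t')$ in $C^\infty$. Since $K$ is bounded in $H^{k+1}$, we conclude that

$$\|v(w)-v(w')\|_k=O(t'),\tag{12}$$

$$v(w)-v(w')=E_Y(w)-E_Y(w')+X+o(t)\quad\text{in }C^0.\tag{13}$$

*Step 3: $t=O(t')$.* By Lemma 3(ii),

$$v(s)=\sum_\alpha\psi_\alpha\big(v(p_{j_\alpha}s)-v(p_{i_\alpha})\big)+b-\sum_j(\chi_j\circ s)\big(v(p_js)-v(s)\big).$$

By (9), the last sum is $\Theta_s(b\circ\sigma_\lambda(s))+o(t)$. Using (9), (10) and (12), we get

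$$v(s)=\sum_{\alpha,q}\psi_\alpha\Theta_{w_{\alpha,q}}\big(v(s_{\alpha,q})\circ\sigma_\lambda(w_{\alpha,q})\big)+O(t')+o(t)\quad\text{in }H^k.$$

Since $k-1-n/2\ge n+1$, estimate (5) and Lemma 3(iii) yield $t\le(C_k\theta+o(1))t+O(t')$. We may assume that $\theta$ was chosen with $C_k\theta\le1/2$. Thus $t=O(t')$.

*Step 4: the limiting cocycle.* Pass to a subsequence such that $Y_s/t\to y_s$, and $v(s)/t\to u_s$ weakly in $H^k$ and strongly in $H^{k-1}$. By Step 3, $(u,y)\ne0$. By Step 1, $u_s\in\mathcal X^k$ and $v(w)/t\to u(w)$. By (8),

$$(1-Q)\beta(u)=0,\qquad\Pi u=0.\tag{14}$$

By (13), the class of $u(w)-E_y(w)$ modulo $\mathfrak g$ depends only on the value of $w$ in $\Gamma$. So does $y(w)=\lim(Z|g_w-Z)/t$, because $Z|g_w-Z|g_{w'}=O(|Z|t)$ in Step 2. Therefore

$$c(w)=A\big(u(w)-E_y(w)\big)+Ly(w)$$

is a function on $\Gamma$, with values in $\mathcal X^{n+1}\subset C^0$. By (3),

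$$c(sw)-c(w)=A(u_s|w+\ell_w\,y_s|w)+L(y_s|w)=c(s)|_{n+1}w.$$

So $c$ is a cocycle. By Proposition 2 it is the coboundary of a continuous field $f$.

Write $f=A\phi'+LZ'$ with $\phi'\in\mathcal X^{n+2}$ and $Z'\in\mathfrak g$. Then (3) gives

$$Au_s+Ly_s=f|_{n+1}s-f=A(\phi'|s-\phi'+\ell_s\,Z'|s)+L(Z'|s-Z').$$

Comparing components in $\mathfrak g^\perp$, we find that $u=\mathcal D(\phi',\lambda')$ for some $\lambda'$. By (14), $u$ lies in $\mathcal E$ and is orthogonal to it, so $u=0$. Now $f|_{n+1}s-f=Ly_s\in\mathfrak g$ for all $s$. Lemma 4 gives $f=0$ and hence $y=0$, a contradiction. □

*Proof* (of Theorem 4) By Proposition 3, $Z$ commutes with every $g_s$, and $\rho(s)h=hg_s^Z$. The map $h$ is $C^1$-close to the identity, so it is a $C^1$-diffeomorphism.

If the word $w$ is trivial in $\Gamma$, then $g_w^Z=\mathrm{id}$, and so $g_w=1$ once $\rho$ is close enough to $\iota$. By Hilbert's basis theorem, finitely many such words define $\mathrm{Hom}(\Gamma,G)$. Thus $s\mapsto g_s$ extends to a homomorphism $\sigma$, and $\rho=h\sigma^Zh^{-1}$.

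Since $\sigma$ is close to $\iota$, Lemma 1 applies to $\sigma(p)$. By Lemma 2, $h$ is smooth near both fixed points of $\sigma(p)^Z$, and analytic there if $\rho$ is. The conjugacy equation spreads this over the two charts of Lemma 1, which cover $S^n$. □

## 4 Unseparated groups

We write $\Lambda$ for the limit set. A *continuum* is a compact connected set.

**Lemma 6** *Let $\Gamma$ be geometrically finite with no cusps of rank one, and let $J\subset\Lambda$ be a continuum. If $g_jo$ and $h_jo$ accumulate only on $J$, there are paths $\pi_j$ from $g_j$ to $h_j$ such that the sets $\pi_jo$ accumulate only on $J$.*

*Proof* First let $J=\{\eta\}$. Remove from the convex hull of $\Lambda$ an invariant family of disjoint open horoballs centred at the parabolic points. Then $\Gamma$ acts cocompactly on the remaining set $X$, and the stabiliser of a horoball $H$ acts cocompactly on $X\cap\partial H$ [6]. We may assume $o\in X$. It suffices to join $g_jo$ to $h_jo$ by chains in $X$ that have uniformly bounded steps and converge to $\eta$.

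The geodesic segments $[g_jo,h_jo]$ converge to $\eta$. Replace each excursion into a horoball $H$ by a chain in $X\cap\partial H$. Only finitely many horoballs exceed a given Euclidean diameter, and a fixed horoball not centred at $\eta$ is eventually missed. So the chains on horoballs not centred at $\eta$ converge to $\eta$.

If $H$ is centred at $\eta$, the entry and exit points tend to infinity in $X\cap\partial H$. The stabiliser of $H$ is virtually abelian of rank at least two, so it has one end. We can therefore choose these chains to tend to infinity in $\partial H$, that is, to $\eta$.

By compactness, this case has a uniform version. For each $\epsilon>0$ there is $\delta>0$ such that orbit points within Euclidean distance $\delta$ of any $\eta\in\Lambda$ are joined by a path within distance $\epsilon$ of $\eta$.

Any two points of a continuum $J$ are joined by a $\delta/2$-chain in $J$. Approximating this chain by orbit points gives, for large $j$, paths from $g_j$ to $h_j$ within distance $\epsilon$ of $J$. Now let $\epsilon$ tend to zero slowly. □

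**Proposition 4** *One-ended convex cocompact groups are unseparated.*

*Proof* Here $\Lambda$ is the boundary of a one-ended hyperbolic group, so it is a locally connected continuum without cut points [4, 7, 30]. Thus $\Lambda\setminus\{\xi\}$ is arcwise connected for every $\xi$, and Lemma 6 applies. □

**Proposition 5** *Let $\Gamma\subset\mathrm{PSL}_2(\mathbb C)$ be a torsion-free Kleinian group with $\partial M$ incompressible and all window subgroups convex cocompact. Then $\Gamma$ is unseparated.*

*Proof* If $\Gamma$ has finite covolume, apply Lemma 6 with $\Lambda=S^2$. Otherwise we compare $\Gamma$ with a geometrically finite model, using the following known results.

(a) By Thurston's hyperbolisation theorem [23], $M$ minus its boundary tori is homeomorphic to the Kleinian manifold of a geometrically finite group $\hat\Gamma$ without cusps of rank one. Let $g\mapsto\hat g$ be the induced isomorphism and $\hat\Lambda$ the limit set.

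(b) Finitely generated subgroups of a geometrically finite group of infinite covolume in $\mathrm{PSL}_2(\mathbb C)$ are geometrically finite [23], and so is the intersection of two of them [29].

(c) The diameters of the components of $S^2\setminus\hat\Lambda$ tend to zero. The boundaries of two components with convex cocompact stabilisers meet in the limit set of the intersection of these stabilisers [21, 29].

(d) There is a continuous Cannon–Thurston map $\kappa:\hat\Lambda\to S^2$ such that $\hat g_jo\to x$ implies $g_jo\to\kappa(x)$. This is the theorem of Mj and Das–Mj for incompressible boundary ([22, Sect. 2.2], [11]), composed with Floyd's map [14] if $\Gamma$ has cusps of rank one.

For a component $\Sigma$ of $\partial\tilde M$, let $\Gamma_\Sigma$ be its stabiliser and $C_\Sigma$ the limit set of $\hat\Gamma_\Sigma$. If $\Sigma$ covers a torus, then $C_\Sigma$ is a point. The remaining $\Sigma$ correspond to the components $\Omega_\Sigma$ of $S^2\setminus\hat\Lambda$.

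For these remaining $\Sigma$, the group $\hat\Gamma_\Sigma$ has no parabolic element. Indeed, such an element would also stabilise a component that covers a torus, giving a parabolic element in a window subgroup. By (b), $\hat\Gamma_\Sigma$ is quasi-Fuchsian, and $\Omega_\Sigma$ is a Jordan domain bounded by $C_\Sigma$.

We may assume $o\in\tilde M$. Fix $\xi\in S^2$ and put $F=\kappa^{-1}(\xi)$. We claim that either $F$ has at most one point, or $F$ lies in one of the Jordan curves $C_\Sigma$ and meets none of the others.

Let $x\in F$ and choose $\gamma_j\in\Gamma$ with $\hat\gamma_jo\to x$, so that $\gamma_jo\to\xi$. We use the following observation.

(∗) *If $k_j\to\infty$ in $\Gamma$ and $k_jo$ stays at bounded distance from $[o,\gamma_jo]$, then $\hat k_jo\to x$.*

Indeed, $k_j^{-1}o$ and $k_j^{-1}\gamma_jo$ have no common limit in $S^2$ along any subsequence. By (d) the same holds in $\hat\Gamma$. So $\hat k_jo$ stays at bounded distance from $[o,\hat\gamma_jo]$, which proves (∗).

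Suppose that $\xi$ is conical. Choose $k_j\to\infty$ with $k_jo$ at bounded distance from the ray $[o,\xi)$. After replacing $(\gamma_j)$ by a sufficiently sparse subsequence, (∗) shows that $x=\lim\hat k_jo$. So $F$ has at most one point.

If $\xi$ is not conical, the ray eventually stays in one component of $\mathbb H^3\setminus\tilde M$, which is bounded by a single $\Sigma$. The segments $[o,\gamma_jo]$ converge to the ray and end in $\tilde M$. Hence they meet $\Sigma$ at points tending to infinity. Applying (∗) with $k_j\in\Gamma_\Sigma$ gives $F\subset C_\Sigma$.

If $F$ met two of the Jordan curves at a common point, then by (c) and (d) the point $\xi$ would be a limit point of a window subgroup. That subgroup is convex cocompact, so $\xi$ would be conical. This proves the claim.

Now let $g_j,h_j$ be as in Definition 1. By (d), the subsequential limits of $\hat g_jo$ and $\hat h_jo$ form a compact subset of $\hat\Lambda\setminus F$. Enclose it in a continuum $J'$. In the first case of the claim choose $J'\subset S^2\setminus F$, and in the second choose $J'\subset S^2\setminus(\Omega_\Sigma\cup F)$. This is possible because both sets are connected surfaces, possibly with boundary.

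For each $\Omega_{\Sigma'}$ that meets $J'$, the set $C_{\Sigma'}\setminus F$ is a circle or an open arc. Choose a continuum $I_{\Sigma'}$ in it that contains $J'\cap C_{\Sigma'}$. As the diameters tend to zero,

$$J=(J'\cap\hat\Lambda)\cup\bigcup_{\Sigma'}I_{\Sigma'}$$

is a continuum in $\hat\Lambda\setminus F$. Apply Lemma 6 to $\hat\Gamma$ and $J$. By (d), the resulting paths, viewed in $\Gamma$, accumulate only on $\kappa(J)\subset S^2\setminus\{\xi\}$. □

## 5 Bending

The next lemma bends an action along walls that are allowed to cross. The bending maps commute because their supports are small.

**Lemma 7** *Let $\Gamma$ be finitely presented, and let $\Delta$ be a subgroup whose coset graph $\Delta\backslash\Gamma$ has more than one end. Let $\sigma_j\to\sigma$ be homomorphisms from $\Gamma$ to $G$ such that:*

(i) *$\sigma(b_0)$ is loxodromic for some $b_0\in\Gamma$;*

(ii) *the groups $\sigma_j(\Delta)$ are finite and lie in a fixed compact set;*

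(iii) *each $g\notin\Delta$ satisfies $\sigma_j(g)\notin\sigma_j(\Delta)$ for large $j$.*

*Then $\sigma$ is a limit of smooth actions that are not $C^1$-conjugate to analytic actions.*

*Proof* There is a function $F:\Delta\backslash\Gamma\to\{0,1\}$ that takes both values infinitely often, such that
$$c_\gamma(g)=F(g\gamma^{-1})-F(g)$$
has finite support on $\Delta\backslash\Gamma$ for every $\gamma$.

By (i) and (ii), all orbits of $\langle b_0\rangle$ on $\Delta\backslash\Gamma$ are infinite. The function $F$ is constant on all but finitely many of them, and eventually constant in both directions on the rest. So both values occur as limits of sequences $F(gb_0^{\pm N})$. Hence there are conjugates $b_1,b_2$ of $b_0^{\pm1}$ for which the integers

$$\nu(b)=\lim_{N\to\infty}F(b^{-N})-F(1)=\sum_{i\ge0}c_b(b^{-i})$$

are different.

Let $b\in\{b_1,b_2\}$, and let $g$ run through representatives of the support of $c_b$. For large $j$, (i) and (ii) show that a relation $\sigma_j(gb^i)\in\sigma_j(\Delta)$ bounds $|i|$ independently of $j$. By (iii), for large $j$ such a relation implies $gb^i\in\Delta$. Fix such a $j$, and write $\bar g=\sigma_j(g)$.

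Choose a point $y$ with trivial stabiliser in the countable group $\bar\Gamma$, and a small ball $B$ around it. Let $\varphi$ be a diffeomorphism that is supported in $\bar\Delta B$, commutes with $\bar\Delta$, preserves $B$ and has infinite order there. It can be taken arbitrarily close to the identity.

The map $\varphi_g=\bar g^{-1}\varphi\bar g$ depends only on $\Delta g$. Given finitely many $g$, we can make $B$ so small that any two of the $\varphi_g$ coincide or have disjoint supports. Since $c_{\gamma\gamma'}(g)=c_\gamma(g\gamma'^{-1})+c_{\gamma'}(g)$, the formula

$$\rho(\gamma)=\bar\gamma\prod_{g\in\Delta\backslash\Gamma}\varphi_g^{\,c_\gamma(g)}$$

is then multiplicative on any prescribed finite subset of $\Gamma$. As $\Gamma$ is finitely presented, we obtain an action $\rho$, arbitrarily close to $\sigma_j$, that is given by this formula on the generators and on $b_1,b_2$.

For small $B$, the map $\rho(b)$ agrees with $\bar b$ near the attracting fixed point of $\bar b$. Also, for $g$ in the support of $c_b$ and $i\ge0$, the ball $\bar b^iB$ meets $\bar g^{-1}\bar\Delta B$ only if $\Delta g=\Delta b^{-i}$. So for large $N$

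$$\rho(b)^N=\bar b^N\varphi^{\nu(b)}\ \text{ on }B,\qquad\rho(b)^N=\bar b^N\ \text{ on }U.\tag{15}$$

Here $U$ is a small neighbourhood of a point, chosen before $B$, that lies outside $\bar\Gamma y$ and is fixed by neither $\bar b_1$ nor $\bar b_2$.

Suppose that $R=h\rho h^{-1}$ is analytic for some $C^1$-diffeomorphism $h$. By Lemma 2, $h$ is analytic near the attracting fixed point of $\bar b$. Off the repelling fixed point, the sequence $R(b)^{-N}h\bar b^N$ is locally eventually constant, so its limit $h_b$ is analytic.

By (15), $h=h_b$ on $U$ and $h=h_b\varphi^{\nu(b)}$ on $B$. The first identity and analytic continuation give $h_{b_1}=h_{b_2}$. The second then gives $\varphi^{\nu(b_1)}=\varphi^{\nu(b_2)}$ on $B$, a contradiction. □

*Proof* (of Theorem 3) Part (i) follows from Proposition 4 and Theorem 4. Part (ii) is Lemma 7 with $\Delta=1$ and $\sigma_j=\iota$.

For (iii), note that the centraliser of $\Gamma$ is compact. So it is finite exactly when $\Gamma$ fixes no non-zero $Z\in\mathfrak g$. This property persists for $\sigma$ near $\iota$ and forces $Z=0$ in Theorem 4. If it fails, Lemma 1 shows that the actions $\iota^Z$, with $Z\ne0$ small and invariant, are not smoothly conjugate to Möbius actions. □

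*Proof* (of Theorem 2) The centraliser of a non-elementary subgroup of $\mathrm{PSL}_2(\mathbb C)$ is trivial in that group. So sufficiency follows from Proposition 5 and Theorem 4, with $Z=0$.

If $\partial M$ is compressible, then $\Gamma$ has more than one end, and Lemma 7 applies with $\Delta=1$. It remains to treat the case where $\partial M$ is incompressible and some $W=\Gamma_\Sigma\cap\Gamma_{\Sigma'}$ is not convex cocompact. Then $\Gamma$ has infinite covolume. We verify the hypotheses of Lemma 7 for representations $\sigma$ arbitrarily close to $\iota$.

*Step 1: ends.* Let $1\ne a\in W$ and $M_a=\langle a\rangle\backslash\tilde M$. The images of $\Sigma$ and $\Sigma'$ are distinct open annuli in $\partial M_a$, and their cores are homologous in $M_a$. Hence, with real coefficients,
$$H^1_c(M_a)\cong H_2(M_a,\partial M_a)\ne0.$$
A compactly supported class vanishes on $a$, because $a$ is represented by loops outside any compact set. So $H^1_c(M_a)\to H^1(M_a)$ is zero. It follows that $M_a$, and with it $\langle a\rangle\backslash\Gamma$, has more than one end.

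*Step 2: a varying trace.* We claim that every neighbourhood of $\iota$ in $\mathrm{Hom}(\Gamma,\mathrm{PSL}_2(\mathbb C))$ contains a holomorphic family $(\sigma_u)$ through $\iota$, parametrised by a ball, with the following property. For some $a\in W$, the function $\operatorname{tr}^2\sigma_u(a)$ is non-constant and takes a value in $[0,4]$.

By the density theorem ([26, Theorem 1.1], [24]), $\iota$ is a limit of isomorphisms $\tau_j$ onto geometrically finite groups without cusps of rank one. By hyperbolic Dehn filling ([2, Theorem 10.1], due to Comar), $\iota$ is also a limit of representations $\tau_j'$ with no parabolic elements in their images.

Lift either sequence to a resolution of singularities of the representation variety. By properness a subsequence converges to a point over $\iota$. So there are arbitrarily small holomorphic families through $\iota$, over balls, that contain infinitely many terms of the sequence.

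If $W$ contains a parabolic element $a$, fix it and use the $\tau_j'$. Then $\operatorname{tr}^2a=4$, while $\operatorname{tr}^2\tau_j'(a)\ne4$ for large $j$, as required.

Otherwise use the $\tau_j$. By (b), $\tau_j(W)$ is geometrically finite. Every parabolic element of $\tau_j(\Gamma)$ lies in a copy of $\mathbb Z^2$, and so comes from a parabolic element of $\Gamma$. Hence $\tau_j(W)$ is convex cocompact.

Suppose that $\sigma_u(a)$ is loxodromic for all $u$ and all $1\ne a\in W$. The members of such a holomorphic family of representations of $W$ are quasiconformally conjugate [3, 28]. Then $W$ is convex cocompact, contrary to assumption. So some $\operatorname{tr}^2\sigma_u(a)$ takes a value in $[0,4]$. It is non-constant because $a$ is loxodromic. This proves the claim.

*Step 3: elements of finite order.* By the open mapping theorem, the set where $\operatorname{tr}^2\sigma_u(a)\in(0,4)$ contains a piece of real hypersurface. The non-faithful members of the family lie in countably many proper complex analytic subsets. So the family contains a faithful $\sigma$ with $\sigma(a)$ elliptic.

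The centraliser of $a$ in $\Gamma$ is $\mathbb Z$ or $\mathbb Z^2$. Write $a=a_0^m$ with $a_0$ primitive in it. Using the open mapping theorem again, choose $\sigma_j\to\sigma$ such that $\sigma_j(a_0)$ has finite order divisible by $m$. Put $\Delta=\langle a\rangle$. Condition (i) of Lemma 7 holds because $\sigma$ is close to $\iota$. Condition (ii) holds because the axes of the rotations $\sigma_j(a_0)$ converge.

To check (iii), suppose that $\sigma_j(g)\in\sigma_j(\Delta)$ for infinitely many $j$. Then $\sigma(g)$ is a rotation about the axis of $\sigma(a_0)$. As $\sigma$ is faithful, $g$ commutes with $a$.

Suppose the centraliser is $\langle a_0,a_1\rangle\cong\mathbb Z^2$, so that $a$ is the fixed parabolic element of Step 2. Write $\sigma(a_i)=\exp X_i$, with $X_i$ close to the nilpotent logarithm of $a_i$. Then $X_1=zX_0$, where $z$ is close to the modulus of the cusp and so is not real. Hence $\sigma(a_1)$ is loxodromic.

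In either case, therefore, $g=a_0^i$ for some $i$. The choice of the order of $\sigma_j(a_0)$ forces $m\mid i$, so $g\in\Delta$.

By Lemma 7, $\sigma$ is a limit of actions that are not smoothly conjugate to Möbius actions. Since $\sigma$ can be arbitrarily close to $\iota$, the group $\Gamma$ is not smoothly stable. □
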